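\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{ex}{Example}[section]
\newtheorem{claim}{Claim}[section]

\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\bG}{\mathbf G}
\newcommand{\RG}{\mathbf R\Gamma}
\newcommand{\oM}{\overline M}
\numberwithin{equation}{section}

\begin{document}

\title[Moduli spaces of sheaves in arbitrary characteristic]{Moduli spaces of sheaves on abelian and K3 surfaces in arbitrary characteristic}
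\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p\geq 0$, and let $X$ be an abelian or K3 surface defined over $k$. We put $\epsilon=0$ in the first case and $\epsilon=1$ in the second. The Mukai vector of a coherent sheaf $E$ is
\[
v(E):=(\rk E,\ c_1(E),\ \chi(E)-\epsilon\rk E)\in\mathbb Z\oplus\NS(X)\oplus\mathbb Z,
\]
and the formula $\langle v(E),v(F)\rangle=-\chi(E,F)$ makes this group an even lattice. For an ample divisor $H$, we write $\cM_H(v)^{ss}$ for the stack of Gieseker semi-stable sheaves with Mukai vector $v$, $\oM_H(v)$ for its moduli scheme, and $M_H(v)$ for the stable locus.

Yoshioka \cite{Y1} proved that $\oM_H(v)$ is a normal variety when $\rk v>0$ and $\langle v^2\rangle>0$, under two assumptions: $k=\mathbb C$, and $H$ is general with respect to $v$. Kaledin, Lehn and Sorger \cite{KLS} gave another proof. Special polarizations over $\mathbb C$ were studied by Zowislok \cite{Zo} and by Arbarello and Sacc\`a \cite{AS}, who obtained normality and irreducibility on K3 surfaces away from totally semi-stable walls. The general case is recorded as unknown in \cite[sect.~2]{Ca}. The approach of \cite{AS} identifies the moduli space locally with a quiver variety by formality \cite{BZ}, \cite{BMM}. Over $\mathbb C$ these quiver varieties are normal by Crawley-Boevey \cite{CB3}, and their natural scheme structure is reduced when the moment map is flat by Zhou \cite{Zh}.

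Our main concern is the case $p>0$. Smooth moduli spaces are well understood there (cf.\ \cite{Ch}, \cite{FL}). At a properly semi-stable sheaf, however, neither formality nor Luna's slice theorem is available. Moreover a ring of invariants need not be Cohen--Macaulay, and it need not commute with reduction modulo $p$. We shall prove the following.

\begin{thm}\label{thm:main}
Let $X$ be an abelian or K3 surface in any characteristic and $H$ any ample divisor. Let $v$ be a Mukai vector with $\rk v>0$ and $\langle v^2\rangle>0$.
\begin{enumerate}
\item $\oM_H(v)_{\rm red}$ is a normal Gorenstein variety with trivial canonical bundle. In particular it is non-empty, irreducible and Cohen--Macaulay.
\item $\oM_H(v)$ is reduced if $\dim\oM_H(v)=\langle v^2\rangle+2$, or if $p=0$.
\item The equality $\dim\oM_H(v)=\langle v^2\rangle+2$ holds if $X$ is abelian, if $H$ is general, or if $M_H(v)\neq\emptyset$.
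\end{enumerate}
\end{thm}

\begin{thm}\label{thm:base}
Assume in addition that $\dim\oM_H(v)=\langle v^2\rangle+2$.
\begin{enumerate}
\item For $\pi:\cM_H(v)^{ss}\to\oM_H(v)$, we have $R^i\pi_*\cO=0$ for $i>0$.
\item Let $\mathcal X$ be a smooth projective family of abelian or K3 surfaces over a complete discrete valuation ring with residue field $k$. Assume that its special fiber is $X$, and that $H$ and $c_1(v)$ come from line bundles on $\mathcal X$. Then the relative moduli scheme is flat, and its scheme-theoretic special fiber is $\oM_H(v)$.
\end{enumerate}
\end{thm}

To our knowledge, for $p>0$ and non-primitive $v$, the Cohen--Macaulay property and Theorem \ref{thm:base} were not known in this generality even for a general $H$. One point is left open. If $p>0$ and $\dim\oM_H(v)>\langle v^2\rangle+2$, we do not know whether $\oM_H(v)$ has nilpotent functions. This situation occurs only on a K3 surface, for a special $H$ admitting no stable sheaf with Mukai vector $v$ (Example \ref{ex}).

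Section \ref{sect:pre} collects what we need on deformations and on the cohomology of $GL(N)$. In section \ref{sect:quiver}, we shall show that the invariant ring of the zero fiber of a flat quiver moment map is Gorenstein in every characteristic (Theorem \ref{thm:gor}). We combine good filtrations, which appear in related questions in \cite{MR} and \cite{Ha}, with Grothendieck duality on a framed moduli space. The weight estimate used there is of the kind due to Van den Bergh \cite{VdB}, Teleman \cite{T} and Halpern-Leistner \cite{HaL}.

In section \ref{sect:normal}, we filter the local rings of $\oM_H(v)$ so that these invariant rings become the associated graded rings. This replaces formality; over $\mathbb C$, a degeneration to the tangent cone was used in \cite{KLS}. Irreducibility is proved in section \ref{sect:irred}, and families are treated in section \ref{sect:base}. The proofs of Theorem \ref{thm:main} (1), (2) are given for twisted semi-stable sheaves.

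\section{Preliminaries}\label{sect:pre}

\subsection{Twisted stability and deformations}
For a $\mathbb Q$-divisor $\beta$ and a torsion free sheaf $E$, we set
\[
h_\beta(E)(m):=\chi(E(mH-\beta))/\rk E .
\]
This polynomial depends only on $v(E)$, and it defines $\beta$-twisted (semi-)stability \cite{MW}. In any characteristic the stack $\cM_H^\beta(v)^{ss}$ has the form $[Q/GL(N)]$, where $Q$ has a projective good quotient $\oM_H^\beta(v)$. The closed orbits correspond to polystable sheaves. See \cite{La1} for $\beta=0$. In general one applies \cite{La2} to modules over $\mathcal End(W)$, for a vector bundle $W$ with $c_1(W)/\rk W=-\beta$.

For a torsion free sheaf $E$, the trace $\Ext^2(E,E)\to H^2(\cO_X)$ is dual to $k\to\End(E)$, so it is surjective. The trace of an obstruction to deforming $E$ is the obstruction to deforming $\det E$ \cite[Thm.~4.5.3]{HL}, and $\Pic X$ is smooth. Hence obstruction theory gives the following.
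\begin{itemize}
\item[(D)] The miniversal deformation ring of $E$ is $k[[\Ext^1(E,E)^\vee]]/J$, where $J$ is contained in the square of the maximal ideal and has at most $\dim\End(E)-1$ generators. The quadratic terms of the elements of $J$ are the components of the map $x\mapsto x\circ x\in\Ext^2(E,E)$.
\end{itemize}
If $E$ is stable, then $J=0$. Thus the stable locus is smooth of dimension $\langle v^2\rangle+2$, and Mukai's non-degenerate form $\operatorname{tr}(x\circ y)$ \cite{Mu} is alternating, even when $p=2$.

\subsection{Cohomology of general linear groups}
Let $G$ be a product of general linear groups. We call a rational $G$-module \emph{good} if it has a good filtration. We shall use three facts.
\begin{itemize}
\item[(G1)] A good module has no higher cohomology. Tensor products of good modules, and cokernels of injections between good modules, are good \cite[II.4]{J}.
\item[(G2)] The coordinate ring of the space of representations of a quiver with a fixed dimension vector is good. Its invariants are generated by the coefficients of the characteristic polynomials of oriented cycles \cite{Do}.
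\item[(G3)] If $\bG=GL(N)$ acts on a finitely generated algebra $B$ over a noetherian ring, then $B^{\bG}$ is finitely generated and each $H^i(\bG,B)$ is a finite $B^{\bG}$-module \cite{FK}, \cite{vdK}.
\end{itemize}
The next lemma is a theorem on formal functions (cf.\ \cite{AHL}).

\begin{lem}\label{lem:formal}
Let $\bG=GL(N)$ act on a finitely generated $k$-algebra $B$. Let $I$ be the ideal of a closed orbit and $\mathfrak m:=I^{\bG}$.
\begin{enumerate}
\item The $\mathfrak m$-adic completion of $B^{\bG}$ is $\varprojlim_l(B/I^l)^{\bG}$.
\item If $H^i(\bG,B/I^l)=0$ for all $l$, then $H^i(\bG,B)_{\mathfrak m}=0$.
\end{enumerate}
\end{lem}

\begin{proof}
By (G3) for the Rees algebra, $T:=\bigoplus_l(I^l)^{\bG}$ is finitely generated and $\bigoplus_lH^i(\bG,I^l)$ is a finite $T$-module. Let $\bigoplus_lC_l$ be a graded submodule which is stable under the maps induced by $I^{l+1}\subset I^l$. The generators of $T$ of positive degree lie in $\mathfrak m$. Hence, for given $l_0$ and $c$,
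\begin{equation}\label{eq:AR}
\operatorname{im}(C_l\to C_{l_0})\subset\mathfrak m^cC_{l_0}\qquad(l\gg0).
\end{equation}
We first take $C_l=H^i(\bG,I^l)$ and $l_0=0$. Under the assumption of (2) we get $H^i(\bG,B)=\mathfrak mH^i(\bG,B)$, and Nakayama's lemma applies. For $i=0$, we see that the ideals $(I^l)^{\bG}\supset\mathfrak m^l$ define the $\mathfrak m$-adic topology.

We next take $C_l=\ker(H^1(\bG,I^l)\to H^1(\bG,B))$. This is the cokernel of $B^{\bG}\to(B/I^l)^{\bG}$, so it is killed by $\mathfrak m^l$. By \eqref{eq:AR}, $C_l\to C_{l_0}$ is zero for $l\gg0$. This proves (1).
\end{proof}

\section{Invariants of moment maps}\label{sect:quiver}

We consider the double of a finite quiver, with $a_{ij}$ arrows from $i$ to $j$. Thus $a_{ij}=a_{ji}$ and $a_{ii}$ is even. For dimension vectors $b,c$, we set
\[
|b|:=\sum_ib_i,\qquad b\cdot c:=\sum_ib_ic_i,\qquad
\langle b,c\rangle:=\sum_{i,j}a_{ij}b_ic_j-2\,b\cdot c .
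\]
For a dimension vector $n\ne0$, let $V_i:=k^{n_i}$ and
\[
R:=\bigoplus_{i,j}\Hom(V_i,V_j)^{\oplus a_{ij}},\qquad S:=k[R],\qquad G:=\prod_iGL(V_i).
\]
The moment map $\mu=\sum_a[x_a,x_{a^*}]$ takes its values in the part of $\mathfrak g=\operatorname{Lie}G$ of total trace $0$. The dual of this space is $\mathfrak p:=\mathfrak g/k$. We set $g:=\dim\mathfrak p$ and $A:=S/(\mu)$. Let $K$ be the Koszul complex of $\mu$, so that $K_j=S\otimes\bigwedge^j\mathfrak p$. We write $A(n)$, $S(n)$, $G(n)$ when $n$ varies.

\begin{defn}
$n$ is \emph{1-connected} if $\langle b,c\rangle\geq1$ whenever $n=b+c$ with non-zero dimension vectors $b,c$.
\end{defn}

\subsection{A vanishing theorem}

\begin{prop}\label{prop:van}
Assume that $n$ is 1-connected.
\begin{enumerate}
\item The $g$ components of $\mu$ form a regular sequence. Thus $K$ resolves $A$.
\item $H^i(G,A)=0$ for $i>0$, and $S^G\to A^G$ is surjective.
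\item The Hilbert series of $A^G$ does not depend on $k$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $n=b^{(1)}+\dots+b^{(s)}$ with $b^{(t)}\neq0$. By 1-connectedness, we can order the summands so that each one after the first pairs positively with the sum of its predecessors. Hence
\[
\langle n,n\rangle+2\geq\sum_t(\langle b^{(t)},b^{(t)}\rangle+2).
\]
By \cite[Thm.~1.1]{CB1}, which holds over any algebraically closed field, these inequalities imply $\dim\mu^{-1}(0)=\dim R-g$.

(2) By (G2), $S$ and $\operatorname{Sym}^t\mathfrak g$ are good. Hence so is $\operatorname{Sym}^t\mathfrak p=\operatorname{Sym}^t\mathfrak g/\operatorname{Sym}^{t-1}\mathfrak g$. For $j\geq1$ we have the exact Koszul sequence
\[
0\to{\textstyle\bigwedge^j}\mathfrak p\to{\textstyle\bigwedge^{j-1}}\mathfrak p\otimes\mathfrak p\to\dots\to\mathfrak p\otimes\operatorname{Sym}^{j-1}\mathfrak p\to\operatorname{Sym}^j\mathfrak p\to0 .
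\]
By (G1) and induction on $j$, every good module $L$ satisfies
\[
H^i(G,L\otimes{\textstyle\bigwedge^j}\mathfrak p)=0\qquad(i\geq\max\{j,1\}).
\]
In particular $H^{i+j}(G,K_j)=0$ for $i>0$, which gives $H^i(G,A)=0$. We also have $H^j(G,K_j)=0$ for $j\geq1$, which gives $H^1(G,(\mu))=0$. Therefore $S^G\to A^G$ is surjective.

(3) For a finite dimensional module $U$, the number $\sum_i(-1)^i\dim H^i(G,U)$ is the coefficient of $1$ in the expansion of its character in Weyl characters. By (1), the character of each graded piece of $A$ is independent of $k$. So (3) follows from (2).
\end{proof}

\subsection{The Gorenstein property}

\begin{thm}\label{thm:gor}
If $n$ is 1-connected, then $A^G$ is a Gorenstein ring of dimension $\langle n,n\rangle+2$.
\end{thm}

\begin{proof}
We set $F:=\bigoplus_iV_i$ and $Y:=R\times F$. Let $Y_b$ be the locally closed subset of points $(x,(f_i))$ such that the subrepresentation generated by the $f_i$ has dimension vector $b$. The open stratum $Y_n$ is the semi-stable locus for a character of $G$, and $G$ acts freely on it. By \cite{Ki}, $P:=Y_n/G$ is smooth and projective over $\Spec k[Y]^G=\Spec S^G$. Since $\det R$ and $\det\mathfrak g$ are trivial, $\omega_P$ is given by the character $\det F^\vee$.

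\begin{claim}\label{claim}
Let $b\neq n$. Assume that $\chi$ is the trivial character, or that $\chi=\det F^\vee$ and $b\neq0$. Then the $G$-equivariant local cohomology of $\cO_Y\otimes\bigwedge^j\mathfrak p\otimes\chi$ along $Y_b$ vanishes for all $j$.
\end{claim}

Proof of the claim: We set $c:=n-b$ and fix decompositions $V_i=V_i'\oplus V_i''$ with $\dim V'=b$. Let $\lambda:\mathbb G_m\to G$ have weight $0$ on $V'$ and weight $1$ on $V''$. Let $G_b$ be the parabolic subgroup preserving $V'$, and let $Y_b^0\subset Y_b$ be the locus where the generated subrepresentation is $V'$.

The locus $Y^0_b$ is open in the subspace of $Y$ of weights $\leq0$. It is a vector bundle over its $\lambda$-fixed locus $Z$, with fibers of weight $-1$. In a family of constant rank, the generated subrepresentation is a subbundle which commutes with base change. Hence $G\times^{G_b}Y_b^0\to Y$ is an immersion with image $Y_b$.

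Thus $Y_b$ is smooth. Along $Z$, its normal bundle $\mathcal N$ is the quotient of the weight $1$ part of $Y$ by $\mathfrak g/\operatorname{Lie}G_b$. So it has pure weight $1$, and
\[
\rk\mathcal N=\sum_{i,j}a_{ij}b_ic_j+|c|-b\cdot c .
\]
The only non-zero local cohomology sheaf of $\cO_Y$ along $Y_b$ has an exhaustive filtration with quotients $\det\mathcal N\otimes(\operatorname{Sym}^t\mathcal N^\vee)^\vee$, $t\geq0$. It is therefore enough to show that
\[
\mathcal G:=\det\mathcal N\otimes(\operatorname{Sym}^t\mathcal N^\vee)^\vee\otimes{\textstyle\bigwedge^j}\mathfrak p\otimes\chi
\]
has no $G_b$-equivariant cohomology on $Y_b^0$.

The weights of $\bigwedge^j\mathfrak p$ are at least $-b\cdot c$. Hence the weights of $\mathcal G_{|Z}$ are at least $\langle b,c\rangle+|c|$ if $\chi$ is trivial, and at least $\langle b,c\rangle$ if $\chi=\det F^\vee$. In both cases they are positive. The functions on the fibers of $Y_b^0\to Z$ have weights $\geq0$, so $H^*(Y_b^0,\mathcal G)$ has positive weights.

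Let $U_b$ be the unipotent radical of $G_b$. Then $k[U_b]$ also has weights $\geq0$. By the Hochschild complex, $H^*(U_b,H^*(Y_b^0,\mathcal G))$ has positive weights. Since $\lambda$ is central in $G_b/U_b$, this module has no $G_b/U_b$-cohomology. This proves the claim.

\smallskip
We pull $K$ back to $Y$, and use the same letter for the induced complex on $P$. Removing the strata $Y_b$, $b\neq n$, one at a time, we get from Claim \ref{claim} and Proposition \ref{prop:van}
\begin{equation}\label{eq:first}
\RG(P,K)\cong\RG(G,K\otimes k[F])\cong\RG(G,K)\cong A^G .
\end{equation}
The second isomorphism holds because the scalars in $G$ act trivially on $K$, and with negative weights on the positive degree part of $k[F]$.

We next twist by $\det F^\vee$. The scalars act on $K\otimes k[F]\otimes\det F^\vee$ with negative weights, so the equivariant cohomology on $Y$ is zero. By Claim \ref{claim}, the only stratum with $b\neq n$ which contributes local cohomology is $Y_0=R\times\{0\}$. The scalars act on $H^{|n|}_{\{0\}}(F,\cO_F)\otimes\det F^\vee$ with weights $\geq0$, and the weight $0$ part is the trivial module $k$. So the contribution of $Y_0$ is $\RG(G,K)[-|n|]$, and
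\begin{equation}\label{eq:second}
\RG(P,K\otimes\omega_P)\cong A^G[1-|n|].
\end{equation}

Both isomorphisms are $S^G$-linear. We have $K^\vee\cong K[-g]$ and $\dim P=\dim R+|n|-g-1$. Let $\omega^\bullet$ be the dualizing complex of $S^G$. By Grothendieck duality for $P\to\Spec S^G$, together with \eqref{eq:first} and \eqref{eq:second},
\[
\mathbf R\Hom_{S^G}(A^G,\omega^\bullet)\cong\RG(P,K^\vee\otimes\omega_P)[\dim P]\cong A^G[\dim R-2g].
\]
Since $A^G$ is a quotient of $S^G$, the left hand side is its dualizing complex. Therefore $A^G$ is Gorenstein of dimension $\dim R-2g=\langle n,n\rangle+2$.
\end{proof}

\subsection{Vertices without loops}
Let $e_i$ be the dimension vector of the vertex $i$. For the underlying reduced schemes, part (2) of the next lemma is in \cite{CB2}.

\begin{lem}\label{lem:refl}
Assume that $a_{ii}=0$, $\langle n,e_i\rangle<0$ and $n\neq e_i$.
\begin{enumerate}
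\item If $\langle n,e_i\rangle=-1$ and $n-e_i$ is 1-connected, then so is $n$.
\item If $p=0$, then $A(n)^{G(n)}\cong A(n-e_i)^{G(n-e_i)}$ as graded rings.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $n=b+c$ with $b,c\ne0$. We may assume that $\langle b,e_i\rangle<0$. Then $b_i>0$ and $\langle c,e_i\rangle\geq0$. If $b=e_i$, then $\langle b,c\rangle=1$. Otherwise $\langle b,c\rangle\geq\langle b-e_i,c\rangle\geq1$.

(2) We set $W:=\bigoplus_jV_j^{\oplus a_{ij}}$, so that $\dim W<2n_i$. The arrows at $i$ give maps $x:V_i\to W$ and $y:W\to V_i$. The equation at $i$ is $yx=0$, and the other equations involve $x,y$ only through $xy\in\End(W)$.

The scheme $\{yx=0\}$ is reduced \cite{DS}. By the first fundamental theorem, its quotient by $GL(V_i)$ is the reduced scheme
\[
\{z\in\End(W)\mid z^2=0,\ \rk z\leq n_i\}.
\]
Since $z^2=0$ implies $\rk z\leq n_i-1$, this scheme is unchanged when $n_i$ is replaced by $n_i-1$. Taking invariants is exact, so we may impose the other equations afterwards.
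\end{proof}

\section{Normality of $\oM_H(v)$}\label{sect:normal}

We fix $H$ and $\beta$ and omit them from the notation. From now on, $\rk v>0$ and $\langle v^2\rangle>0$.

\subsection{A filtration of the local ring}\label{subsect:filt}
Let $E=\bigoplus_iE_i\otimes V_i$ be a polystable sheaf with $v(E)=v$, where the $E_i$ are distinct stable sheaves. We set
\[
v_i:=v(E_i),\qquad n_i:=\dim V_i,\qquad a_{ij}:=\dim\Ext^1(E_i,E_j).
\]
In the notation of section \ref{sect:quiver}, we have $G=\operatorname{Aut}E$, $R=\Ext^1(E,E)$ and $\langle b,c\rangle=\langle\sum b_iv_i,\sum c_iv_i\rangle$. We choose dual bases of $\Ext^1(E_i,E_j)$ and $\Ext^1(E_j,E_i)$ for $i\neq j$, and a symplectic basis of each $\Ext^1(E_i,E_i)$. Then $x\circ x=\mu(x)$.

Let $\Spec B\subset Q$ be the preimage of an affine neighborhood of $[E]\in\oM(v)$, and let $I$ be the ideal of the closed orbit $\bG/G$ of $E$. The modules $I^l/I^{l+1}$ are homogeneous vector bundles on this orbit. Their fibers form a graded $G$-algebra $\gr_E$, which is the associated graded ring of the miniversal deformation ring. By (D), we have an equivariant surjection
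\begin{equation}\label{eq:cone}
A\to\gr_E .
\end{equation}
Since $\bG/G$ is affine, Shapiro's lemma gives
\begin{equation}\label{eq:shapiro}
H^i(\bG,I^l/I^{l+1})=H^i(G,\gr_E^l).
\end{equation}
We set $O_{E,l}:=(B/I^l)^{\bG}$. This finite dimensional algebra is the ring of functions on an infinitesimal neighborhood of $E$ in the stack. By Lemma \ref{lem:formal}, $\widehat O_E:=\varprojlim O_{E,l}$ is the completed local ring of $\oM(v)$ at $[E]$. We filter it by the kernels of the maps $\widehat O_E\to O_{E,l}$.

\begin{prop}\label{prop:local}
Assume that $n$ is 1-connected. Then $\gr_E=A$ and $\gr\widehat O_E=A^G$. Moreover $\oM(v)$ is Gorenstein of dimension $\langle v^2\rangle+2$ at $[E]$, and $R^i\pi_*\cO$ vanishes at $[E]$ for $i>0$.
\end{prop}

\begin{proof}
In the notation of (D), we choose $f_1,\dots,f_g\in J$ whose quadratic terms are the components of $\mu$. These terms are linearly independent and $J$ has at most $g$ generators, so the $f_t$ generate $J$. Their initial forms are a regular sequence. Hence \eqref{eq:cone} is an isomorphism.

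By \eqref{eq:shapiro} and Proposition \ref{prop:van}, the modules $I^l/I^{l+1}$ have no higher cohomology. Therefore $\gr\widehat O_E=A^G$, and Lemma \ref{lem:formal} (2) gives the vanishing of $R^i\pi_*\cO$.

By Theorem \ref{thm:gor}, a homogeneous system of parameters of $A^G$ is a regular sequence of length $\langle v^2\rangle+2$. We lift it to $\widehat O_E$. The lift is a regular sequence, and the associated graded ring of the quotient is Artinian and Gorenstein. So the quotient itself is Artinian with a one-dimensional socle. Hence $\widehat O_E$ is Gorenstein of the stated dimension.
\end{proof}

\subsection{Nef Mukai vectors}
We borrow some terms from the theory of linear systems. The role of nef vectors and of the vector $w$ below is known from the classification of walls by Bayer and Macr\`i \cite{BM}.

\begin{defn}
A Mukai vector is \emph{effective} if it is the Mukai vector of a non-zero semi-stable sheaf $E$ with $h_\beta(E)=h_\beta(v)$. An effective vector $u$ is \emph{nef} if $\langle u,u'\rangle\geq0$ for all effective $u'$.
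\end{defn}

Non-isomorphic stable sheaves $E,E'$ with the same $h_\beta$ satisfy $\langle v(E),v(E')\rangle\geq0$. Hence we have the following.
\begin{itemize}
\item[$(*)$] If $u$ is effective but not nef, then there is a stable sheaf $T$ such that $\langle v(T)^2\rangle=-2$ and $\langle u,v(T)\rangle<0$. It is a summand of every polystable sheaf with Mukai vector $u$, and
\[
\langle(u-v(T))^2\rangle=\langle u^2\rangle-2\langle u,v(T)\rangle-2\geq\langle u^2\rangle .
\]
\end{itemize}

Let $\Lambda$ be the lattice spanned by $v$ and the effective vectors. Its elements of rank $0$ have the form $(0,D,(D,\beta))$ with $(D,H)=0$. By the Hodge index theorem they form a negative definite sublattice, which has corank $1$. Since $\langle v^2\rangle>0$, $\Lambda$ has signature $(1,\rk\Lambda-1)$.

\begin{lem}\label{lem:conn}
Let $v$ be nef, and let $v=u_1+u_2$ with $u_1,u_2$ effective. Then $\langle u_1,u_2\rangle\geq1$. If equality holds, then there is a nef vector $w$ with $\langle w^2\rangle=0$ and $\langle v,w\rangle=1$.
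\end{lem}

\begin{proof}
We set $c:=\langle u_1,u_2\rangle$. Since $v$ is nef, $\langle u_i^2\rangle\geq-c$. By the signature, $\langle u_1^2\rangle\langle u_2^2\rangle\leq c^2$, with equality only if the $u_i$ are proportional. If $c\leq0$, then equality holds. So the $u_i$ are positive multiples of $v$, and $c>0$, a contradiction.

Assume that $c=1$. Then the numbers $\langle u_i^2\rangle$ are even and non-negative, and their product is at most $1$. Hence one of the $u_i$ is isotropic, and it pairs to $1$ with $v$.

Among the effective isotropic vectors $w$ with $\langle v,w\rangle=1$, we take one of least rank. If $w$ is not nef, then $(*)$ gives an effective $w'=w-v(T)$ with $\langle w'^2\rangle\geq0$ and $0\leq\langle v,w'\rangle\leq1$. By the signature, $\langle w'^2\rangle=0$ and $\langle v,w'\rangle=1$. This contradicts the choice of $w$.
\end{proof}

\begin{lem}\label{lem:generic}
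Let $v$ be nef, and let $E$ be as in \ref{subsect:filt}. Assume that $\sum_i(\langle v_i^2\rangle+2)=\langle v^2\rangle+2$. Then
\begin{equation}\label{eq:star}
E=E_0\oplus F_1\oplus\dots\oplus F_j,\qquad j\geq0,
\end{equation}
with distinct stable summands. If $j>0$, then all the $F_a$ have the same isotropic Mukai vector $w$, and $\langle v(E_0),w\rangle=1$.
\end{lem}

\begin{proof}
We first assume that equality never holds in Lemma \ref{lem:conn}. If $E$ is not stable, then
\[
\langle v^2\rangle=\sum_in_i(\langle v_i^2\rangle+\langle v_i,v-v_i\rangle)\geq\sum_i(\langle v_i^2\rangle+2),
\]
contrary to our assumption. So $E$ is stable.

Otherwise we take $w$ as in Lemma \ref{lem:conn}. Exactly one stable summand $E_0$, of multiplicity $1$, is not orthogonal to $w$, and $\langle v_0,w\rangle=1$. By the signature, each of the other $v_i$ has square $-2$ or is a positive integral multiple of $w$. We write $v=v_0+jw+u$, where $u$ collects the other summands of square $-2$. Then
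\[
\sum_i(\langle v_i^2\rangle+2)\leq\langle v_0^2\rangle+2+2j,\qquad
\langle v^2\rangle=\langle v_0^2\rangle+2j+\langle v-u,u\rangle+\langle v,u\rangle .
\]
If $u\neq0$, then $\langle v-u,u\rangle\geq1$ and $\langle v,u\rangle\geq0$, which is impossible. So $u=0$ and the inequality is an equality. This means that there are $j$ distinct summands with Mukai vector $w$.
\end{proof}

\begin{thm}\label{thm:nef}
If $v$ is nef, then the scheme $\oM(v)$ is normal and Gorenstein of pure dimension $\langle v^2\rangle+2$, and its canonical bundle is trivial. The sheaves \eqref{eq:star} form a dense subset.
\end{thm}

\begin{proof}
By Lemma \ref{lem:conn}, the dimension vector of every polystable sheaf is 1-connected. So Proposition \ref{prop:local} gives the Gorenstein property and the dimension.

We stratify $\oM(v)$ by the finitely many types $(v_i,n_i)_i$. A stratum has dimension $\sum_i(\langle v_i^2\rangle+2)$, which is even. By Lemma \ref{lem:generic}, every point outside a closed subset of codimension at least $2$ has the form \eqref{eq:star}.

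At such a point $G$ is a torus. Apart from the loops, the quiver has one pair of arrows $x_a,y_a$ joining $E_0$ to each $F_a$, and $(\mu)=(x_1y_1,\dots,x_jy_j)$. Hence $A^G$ is the polynomial ring on the loops. By Proposition \ref{prop:local}, the direct sum map
\[
M(v_0)\times\bigl(M(w)^j\setminus\text{diagonals}\bigr)/\mathfrak S_j\to\oM(v)
\]
induces isomorphisms on the associated graded rings of the completed local rings. It is therefore \'etale. Being injective, it is an open immersion.

Thus $\oM(v)$ is smooth in codimension $1$, and it is normal by Serre's criterion. The Pfaffians of Mukai's forms trivialize the canonical bundle on these disjoint open sets. Since their union has a complement of codimension at least $2$, the canonical bundle of $\oM(v)$ is trivial.
\end{proof}

\section{Irreducibility of $\oM_H(v)$}\label{sect:irred}

\subsection{General twists}
We write $v=mv_{\rm pr}$ with $v_{\rm pr}$ primitive. Let $\cM^\mu(u)$ be the stack of torsion free sheaves with Mukai vector $u$ which are slope semi-stable with respect to $H$. Let $\mathcal S$ be the set of Mukai vectors of the non-zero direct summands of the sheaves in $\cM^\mu(jv_{\rm pr})$, $1\leq j\leq m$. It is finite by boundedness.

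We say that $\beta$ is \emph{general} if non-proportional elements of $\mathcal S$ have different $h_\beta$. This excludes finitely many hyperplanes. For a general $\beta$, the Mukai vectors of the stable factors of a point of $\oM_H^\beta(jv_{\rm pr})$ are multiples of $v_{\rm pr}$.

\begin{lem}\label{lem:nonempty}
If $\beta$ is general, then $\oM_H^\beta(v_{\rm pr})\neq\emptyset$.
\end{lem}

\begin{proof}
Let $H'$ be a general polarization whose direction is very close to that of $H$. For $t\gg0$, the class $L:=c_1(v_{\rm pr}e^{tH'})$ is ample and lies in the chamber of $H'$. The polarized surface $(X,L)$ lifts to characteristic $0$ by \cite{De} and \cite{NO}. The N\'eron--Severi lattice of the geometric generic fiber embeds in $\NS(X)$, so $L$ is still general there.

By \cite[Thm.~0.1, 8.1]{Y2}, this fiber carries a stable sheaf with Mukai vector $v_{\rm pr}e^{tH'}$. The relative moduli space is proper, so $X$ carries a semi-stable one. Twisting back, we get $\oM_{H'}(v_{\rm pr})\neq\emptyset$.

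We now use the wall-crossing argument of \cite{Y3}. Let $e(\ )$ be the virtual Poincar\'e series in a variable $z$, defined by $\ell$-adic cohomology. The Harder--Narasimhan factors of a sheaf satisfy $\Ext^2(E_j,E_i)=\Hom(E_i,E_j)^\vee=0$ for $i<j$. Hence, for $u\in\mathcal S$,
\[
e(\cM^\mu(u))=\sum z^{2\sum_{i<j}\langle u_i,u_j\rangle}\prod_ie(\cM_H^\beta(u_i)^{ss}).
\]
The sum is over the unordered collections of pairwise non-proportional $u_i\in\mathcal S$ with $\sum u_i=u$.

The same formula holds with $\cM_{H'}(u_i)^{ss}$ in place of $\cM_H^\beta(u_i)^{ss}$. By induction on the rank, $e(\cM_H^\beta(u)^{ss})=e(\cM_{H'}(u)^{ss})$. For $u=v_{\rm pr}$ this series is not zero.
\end{proof}

The following argument goes back to Mukai and is due in this form to Kaledin, Lehn and Sorger \cite[sect.~4]{KLS}. We repeat it to show that it does not depend on $p$.

\begin{prop}\label{prop:KLS}
If $\beta$ is general, then $\oM_H^\beta(v)$ is non-empty and connected.
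\end{prop}

\begin{proof}
Let $Y$ be a connected component consisting of stable sheaves. It is smooth and projective of even dimension $d=\langle v^2\rangle+2$. We first show that there is no other component.

Let $\mathcal E$ be a twisted universal family on $Y\times X$. For a semi-stable $F$ with $v(F)=v$, we set $C_F:=\mathbf R\Hom_{p_Y}(F,\mathcal E)[1]$. If $[F]\notin Y$, then $C_F$ is locally free of rank $d-2$.

For $F_0=\mathcal E_y$, we represent $C_{F_0}$ by a complex of locally free twisted sheaves $W_{-1}\to W_0\to W_1$. Away from $y$, the first map is fiberwise injective and the second is surjective. At $y$ both drop rank by one. Their degeneracy schemes are the reduced point $y$, because Mukai's form is non-degenerate.

We blow up $y$, with exceptional divisor $D$. Then we saturate the image of the first map and replace $W_1$ by the image of the second. The middle cohomology $W$ is locally free of rank $d-2$, with class $[C_{F_0}]-[\cO_D(D)]+[\cO_D]$.

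We compute Chern numbers on a finite cover of $Y$ which kills the twist, and divide by its degree. Then $c(W)=c(C_{F_0})/(1-D^2)$, so
\[
0=c_d(W)=c_d(C_{F_0})+D^d=c_d(C_{F_0})-1 .
\]
By the Grothendieck--Riemann--Roch theorem, $c_d(C_F)$ depends only on $v(F)$. It would be $0$ for $[F]\notin Y$. Hence there is no such $F$.

We now use induction on $m$. If $m=1$, every semi-stable sheaf is stable, and Lemma \ref{lem:nonempty} completes the proof. If $m>1$, the properly semi-stable locus is the union of the images of
\[
\oM_H^\beta(jv_{\rm pr})\times\oM_H^\beta((m-j)v_{\rm pr}),\qquad 0<j<m .
\]
These images are connected, and they all contain $E^{\oplus m}$ for $E\in\oM_H^\beta(v_{\rm pr})$. By the first part, every connected component meets their union.
\end{proof}

\subsection{Arbitrary twists}
Let $\beta$ be arbitrary, and let $\beta'$ be general and very close to $\beta$. Then a $\beta'$-twisted semi-stable sheaf is $\beta$-twisted semi-stable, so we have a morphism
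\[
\phi:\oM_H^{\beta'}(v)\to\oM_H^\beta(v).
\]
In particular $v$ is always effective. To test the $\beta'$-twisted stability of a $\beta$-twisted semi-stable sheaf, it suffices to consider its subsheaves with the same $h_\beta$.

\begin{prop}\label{prop:irred}
If $v$ is nef, then $\oM_H^\beta(v)$ is irreducible.
\end{prop}

\begin{proof}
By Theorem \ref{thm:nef}, the irreducible components are disjoint, and each contains a sheaf $E$ of the form \eqref{eq:star}. By Proposition \ref{prop:KLS}, it suffices to show that $[E]\in\operatorname{im}\phi$. This is clear if $j=0$.

Let $j>0$, and assume that $h_{\beta'}(w)<h_{\beta'}(v)$. Since $\Ext^1(E_0,F_a)\cong k$, there is an extension
\[
0\to F_1\oplus\dots\oplus F_j\to E'\to E_0\to0
\]
all of whose components are non-zero. Then $\Hom(E',F_a)=0$ for all $a$. Hence every proper subsheaf of $E'$ with the same $h_\beta$ is a sum of some of the $F_a$, and $E'$ is $\beta'$-twisted stable.

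If $h_{\beta'}(w)>h_{\beta'}(v)$, we use the extension in the opposite direction and argue with quotients.
\end{proof}

\subsection{Removing rigid summands}
We finally drop the assumption that $v$ is nef. Applying $(*)$ repeatedly, we obtain stable sheaves $T_1,\dots,T_s$ such that
\[
v':=v-v(T_1)-\dots-v(T_s)
\]
is nef. The process stops because the rank decreases, and it never reaches $0$ because the square does not decrease. In particular $\langle v'^2\rangle\geq\langle v^2\rangle>0$. By $(*)$, the proper morphism
\[
\iota:\oM(v')\to\oM(v),\qquad E'\mapsto E:=E'\oplus T_1\oplus\dots\oplus T_s
\]
is bijective on closed points.

\begin{prop}\label{prop:remove}
$\iota$ is a closed immersion. It is an isomorphism if $\langle v'^2\rangle=\langle v^2\rangle$ or $p=0$.
\end{prop}

\begin{proof}
Let $E'$ be polystable. We use the notation of \ref{subsect:filt} for $E$, and let $n'\leq n$ be the dimension vector of $E'$ in the same quiver. It is 1-connected by Lemma \ref{lem:conn}. The direct sum defines a morphism of stacks, hence maps
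\[
\iota_l^*:O_{E,l}\to O_{E',l},\qquad l\geq2 .
\]
These algebras are finite dimensional. By Lemma \ref{lem:formal}, it suffices to show that the $\iota_l^*$ are surjective, and that they are bijective under the additional assumptions.

(I) \emph{Surjectivity.} We shall construct functions near $E$ without assuming that $n$ is 1-connected. Let $\mathcal C$ be the abelian category of sheaves which have a filtration of length $l$ whose quotients are finite direct sums of the $E_i$. It has finitely many simple objects, finite dimensional $\Ext^1$ groups and bounded Loewy length. By Gabriel's theorem \cite{Ga}, the $E_i$ have projective covers $P_i$ in $\mathcal C$. The functor $(\Hom(P_i,\ ))_i$ identifies $\mathcal C$ with a category of representations of our quiver, compatibly with the chosen bases of $\Ext^1(E_i,E_j)$.

Let $\mathcal F$ be the universal family over $\Spec B/I^l$, viewed as a quasi-coherent sheaf on $X$. For a $B/I^l$-module $L$, the $I$-adic filtration of $\mathcal F\otimes L$ has length at most $l$, and its quotients are direct sums of the $E_i$. So $\mathcal F\otimes L$ is a filtered union of objects of $\mathcal C$. Therefore the functor
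\[
L\mapsto\Hom(P_i,\mathcal F\otimes L)
\]
is exact and commutes with direct sums. It is thus the tensor product with the flat module $\Hom(P_i,\mathcal F)$. Reducing modulo $I$, we see that this module is locally free of rank $n_i$.

We obtain a morphism $[\Spec(B/I^l)/\bG]\to[R/G]$. It sends $E$ to $0$ and is the identity on $G$ and on $\Ext^1(E,E)$. Pulling back functions, we get a filtered homomorphism $S(n)^{G(n)}\to O_{E,l}$. We compose it with $\iota_l^*$. By Proposition \ref{prop:local} for $E'$, the associated graded map in degrees $<l$ is the restriction
\[
S(n)^{G(n)}\to S(n')^{G(n')}\to A(n')^{G(n')}.
\]
The first arrow is surjective by (G2), and the second by Proposition \ref{prop:van} (2). Hence $\iota_l^*$ is surjective.

(II) \emph{Bijectivity.} It is enough to prove
\begin{equation}\label{eq:count}
\dim O_{E,l}\leq\sum_{t<l}\dim A(n)_t^{G(n)}=\sum_{t<l}\dim A(n')_t^{G(n')},
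\end{equation}
because the last sum is $\dim O_{E',l}$. The vector $n'$ is obtained from $n$ by a sequence of steps as in Lemma \ref{lem:refl}.

If $p=0$, then \eqref{eq:cone} is surjective on invariants. So the inequality follows from \eqref{eq:shapiro}, and the equality from Lemma \ref{lem:refl} (2).

Assume that $\langle v'^2\rangle=\langle v^2\rangle$. By $(*)$, the pairing is $-1$ at every step. Hence $n$ is 1-connected by Lemma \ref{lem:refl} (1), and Proposition \ref{prop:local} gives the inequality. By Proposition \ref{prop:van} (3), the two sums in \eqref{eq:count} are the same as in characteristic $0$, where they are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:nef} and Proposition \ref{prop:irred}, $\oM(v')$ is a normal Gorenstein variety of dimension $\langle v'^2\rangle+2$ with trivial canonical bundle. By Proposition \ref{prop:remove}, $\iota$ identifies it with $\oM(v)_{\rm red}$. This proves (1). The dimension condition in (2) means $\langle v'^2\rangle=\langle v^2\rangle$, so the same proposition proves (2).

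For (3), it suffices to show that $v$ is nef. If it is not, then $(*)$ gives a rigid stable sheaf $T$ which is a proper summand of every polystable sheaf with Mukai vector $v$. This is impossible if $M_H(v)\neq\emptyset$. If $H$ is general, then $v(T)$ is proportional to $v$, contrary to $\langle v(T)^2\rangle=-2$. If $X$ is abelian, then tensoring by $\Pic^0(X)$ moves $\det T$, so $T$ is not rigid.
\end{proof}

\begin{ex}\label{ex}
Let $X$ be a K3 surface with a divisor $D$ such that $(D,H)=0$ and $(D^2)=-4$. For a subscheme $Z$ of length $2$, the sheaf $I_Z\oplus\cO_X(D)^{\oplus2}$ is semi-stable. Its Mukai vector is $v=(3,2D,-3)$, and $\langle v^2\rangle=2$. Removing one copy of $\cO_X(D)$ gives the nef vector $v'=(2,D,-2)$ with $\langle v'^2\rangle=4$. Hence $\oM_H(v)_{\rm red}\cong\oM_H(v')$ has dimension $6$, while $\langle v^2\rangle+2=4$.
\end{ex}

\section{Base change}\label{sect:base}

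\begin{proof}[Proof of Theorem \ref{thm:base}]
We saw in part (II) of the proof of Proposition \ref{prop:remove} that the dimension vector of every polystable sheaf is 1-connected. So (1) follows from Proposition \ref{prop:local}.

Let $\mathfrak o$ be the valuation ring and $\varpi$ a uniformizer. The relative moduli scheme $\overline{\mathfrak M}$ is projective over $\mathfrak o$, and it is the quotient of an $\mathfrak o$-scheme $\mathcal Q$ by $\bG$ \cite{La1}. The component of $\Pic(\mathcal X/\mathfrak o)$ given by $c_1(v)$ is smooth over $\mathfrak o$. Hence, as in (D), the relative deformation ring of a polystable sheaf on $X$ is a power series ring over $\mathfrak o$ modulo at most $g$ equations.

By the proof of Proposition \ref{prop:local}, the reductions of these equations form a regular sequence. So $\mathcal Q$ is flat over $\mathfrak o$ along the closed orbits of its special fiber. The flat locus is open and invariant, so $\mathcal Q$ is flat.

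Let $\Spec B\subset\mathcal Q$ be the preimage of an affine open subset of $\overline{\mathfrak M}$. Then $B^{\bG}\subset B$ is flat over $\mathfrak o$, and we have an exact sequence
\[
0\to B^{\bG}/\varpi\to(B/\varpi)^{\bG}\to H^1(\bG,B)\overset{\varpi}{\to}H^1(\bG,B)\to H^1(\bG,B/\varpi).
\]
The last term is zero by (1). By (G3) and Nakayama's lemma, $H^1(\bG,B)$ vanishes along the special fiber. Therefore $B^{\bG}/\varpi=(B/\varpi)^{\bG}$, which proves (2).
\end{proof}

\end{document}
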